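# The Erdős–Hajnal problem on high-girth subgraphs has a positive answer at $\aleph_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Hajnal asked whether every graph of infinite chromatic number has a subgraph of large girth and infinite chromatic number. Kohlmeyer and Kruer recently showed that the answer is negative. We prove, in ZFC, that the answer is positive for every graph of chromatic number at least $\aleph_2$, whatever its cardinality. In fact, the sparse incomparability lemma holds inside every such graph. Under Martin's axiom, the same is true for every uncountably chromatic graph with fewer than $2^{\aleph_0}$ vertices.

## 1. Introduction

Graphs in this paper are simple and may be infinite, and subgraphs need not be induced. We write $\chi(G)$ for the chromatic number of $G$, and $H\to A$ if there is a homomorphism from $H$ to $A$. A finite graph is *$k$-degenerate* if its vertices can be ordered so that each has at most $k$ earlier neighbours.

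Erdős [3] proved that there are finite graphs whose girth and chromatic number are both arbitrarily large. Erdős and Hajnal asked whether such graphs occur inside every graph of huge chromatic number (see [4]). The infinitary form of their question is as follows.

**Problem 1.1 (Erdős and Hajnal).** Given $g$, does every graph of infinite chromatic number contain a subgraph with girth greater than $g$ and infinite chromatic number?

Rödl [16] proved that triangles can be avoided, and Steiner [17] proved the same for all short odd cycles. Positive answers were also obtained for particular families, among them the shift graphs (Tardos and Walczak, see [18]) and the Burling graphs (Pettie, Tardos, and Walczak [15]). Kohlmeyer and Kruer [10] then answered Problem 1.1 in the negative. In the sharpened form due to Nguyen and Walczak [14], there are finite graphs of arbitrarily large chromatic number whose $C_4$-free subgraphs are all $3$-colourable.

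The disjoint union of these graphs has chromatic number $\aleph_0$. This leaves the possibility that some larger chromatic number does force the desired subgraphs. We show that $\aleph_2$ does.

**Theorem 1.2.** *Let $G$ be a graph with $\chi(G)\ge\aleph_2$. For all integers $g\ge3$ and $k\ge1$, $G$ has a finite $k$-degenerate subgraph with girth greater than $g$ and chromatic number $k+1$. Consequently, $G$ has a subgraph with girth greater than $g$ and infinite chromatic number.*

In the last sentence, "infinite" cannot be replaced by "uncountable" when $g\ge4$, since every uncountably chromatic graph contains a four-cycle [5].

The theorem belongs to the study of the finite subgraphs forced by uncountable chromatic number. Erdős and Hajnal [5] showed that the finite graphs present in every uncountably chromatic graph are exactly the bipartite ones. Erdős, Hajnal, and Shelah [6] showed that all sufficiently long odd cycles are present, which gives the case $k=2$ of Theorem 1.2. Their conjecture that every such graph contains all finite subgraphs of some iterated shift graph was refuted by Hajnal and Komjáth [7]. Lambie-Hanson [12] showed that the chromatic numbers of the finite subgraphs can grow arbitrarily slowly.

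The closest positive results that we know of need extra hypotheses. Komjáth and Shelah [11] found explicit unavoidable classes of finite graphs when $|G|=\chi(G)=\lambda^+$ and $\lambda^{\aleph_0}=\lambda$. Halevi, Kaplan, and Shelah [9] found all finite subgraphs of an iterated shift graph when $G$ is stable and $\chi(G)>\beth_2$. Theorem 1.2 makes no assumption on the cardinality or the first-order theory of $G$.

The proof gives more. The sparse incomparability lemma of Nešetřil and Rödl [13] says that, for finite graphs $A\not\to B$, some finite graph of large girth maps to $A$ but not to $B$. We find such a graph inside any prescribed host of chromatic number at least $\aleph_2$.

**Theorem 1.3.** *Let $A,B$ be non-null finite graphs with $A\not\to B$, and let $g\ge3$. Every graph $G$ with $\chi(G)\ge\aleph_2$ has a finite $|B|$-degenerate subgraph $H$ with girth greater than $g$ such that $H\to A$ and $H\not\to B$.*

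We do not decide the case $\chi(G)=\aleph_1$ in ZFC, but the method gives the following.

**Theorem 1.4.** *Assume Martin's axiom. Then the conclusions of Theorems 1.2 and 1.3 hold for every uncountably chromatic graph with fewer than $2^{\aleph_0}$ vertices.*

Section 2 states the key lemma and deduces Theorems 1.2 and 1.3. Sections 3 and 4 prove the key lemma. Section 5 proves Theorem 1.4 and gives consequences for classes of finite graphs.

## 2. Key lemma

All three theorems follow from a description of the graphs that lack the desired subgraphs. Sums, products, and powers involving $\omega$ are those of ordinal arithmetic, and $\operatorname{otp}$ denotes order type.

**Theorem 2.1.** *Let $A,B$ be non-null finite graphs with $A\not\to B$, and let $g\ge3$. Every graph $G$ satisfies at least one of the following:*

1. *$G$ has a finite $|B|$-degenerate subgraph $H$ with girth greater than $g$ such that $H\to A$ and $H\not\to B$.*
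2. *$V(G)$ has a well-ordering and a partition into at most $|A||B|$ parts such that, for every vertex $v$, the earlier neighbours of $v$ in its own part have order type less than $\omega^{g+3}$.*

**Proof of Theorems 1.2 and 1.3, assuming Theorem 2.1.** In the second outcome, every vertex has only countably many earlier neighbours in its own part. Each part can then be coloured greedily with $\aleph_1$ colours, so $\chi(G)\le\aleph_1$. This proves Theorem 1.3.

Taking $A=K_{k+1}$ and $B=K_k$ gives the first assertion of Theorem 1.2. Deleting finitely many vertices leaves the chromatic number uncountable and unchanged. We can therefore choose these subgraphs for $k=1,2,\ldots$ to be pairwise disjoint, and their union proves the second assertion. ∎

Here is the idea of the proof when $B=K_k$. We colour $G$ by transfinite recursion, one countable block at a time. We maintain that there is no *refutation*, meaning a high-girth graph among the uncoloured vertices whose edges to the coloured vertices make it impossible to colour. If every colouring of the next block had a refutation, we would glue finitely many of them to the block and refute the previous stage.

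The gluing creates no short cycle provided that, in each refutation, nearby edges go back to different blocks. To restore this property after gluing, we redirect some edges to other neighbours of the same colour. An ordinal weight measures how much room each edge needs for all its future redirections.

Attaching a separate graph for each colouring of what came before is a classical device, going back to Tutte [2] and Zykov [19]. The way the backward edges are spread out was suggested by the augmented trees of Alon, Kostochka, Reiniger, West, and Zhu [1] and by the game approach of [15]. Closing a countable set under finite transversals is the standard argument for colouring numbers, as in [5].

## 3. Refutations

Throughout Sections 3 and 4, fix $A,B,g,G$ as in Theorem 2.1, and let $V:=V(G)$. A *type* is a pair $t=(a,b)\in V(A)\times V(B)$.

### 3.1. Obstacles

An *obstacle* consists of a finite graph $H$, a homomorphism $\lambda\colon H\to A$, and a finite set $L$ of *legs*. Each leg $e$ has a *root* $r(e)\in V(H)$ and a type $t(e)=(a(e),b(e))$ such that $a(e)$ is adjacent to $\lambda(r(e))$ in $A$. We require the following.

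- **(O1)** $H$ has girth greater than $g$.
- **(O2)** $V(H)$ has an ordering in which, for each vertex, the number of its earlier neighbours plus the number of legs rooted at it is at most $|B|$.
- **(O3)** There is no homomorphism $f\colon H\to B$ such that $f(r(e))$ is adjacent to $b(e)$ for all $e\in L$.

One should think of a leg as an edge to a vertex outside $H$ whose images in $A$ and $B$ are already fixed.

The *distance* between two legs is the distance between their roots in $H$. Two legs are *close* if their distance is at most $g$. Let $n_d(e)$ be the number of legs at distance exactly $d$ from $e$, counting $e$ itself when $d=0$. The *weight* of $e$ is the ordinal
$$\rho(e):=\omega^{g}\cdot n_0(e)+\omega^{g-1}\cdot n_1(e)+\cdots+n_g(e)<\omega^{g+1}.$$
Comparing weights amounts to comparing the vectors $(n_0,\ldots,n_g)$ lexicographically.

### 3.2. States

A *state* $\sigma$ of *length* $\tau$, where $\tau$ is an ordinal, is a sequence $(X_i)_{i<\tau}$ of pairwise disjoint countable subsets of $V$, called *blocks*, together with an assignment of a type to each vertex of $W_\sigma:=\bigcup_{i<\tau}X_i$. For a vertex $v\in V$, a type $t$, and an ordinal $\rho$, let
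$$\begin{aligned}
I_\sigma(v,t)&:=\{i<\tau: v\text{ has a neighbour of type }t\text{ in }X_i\},\\
I_\sigma(v,t;\rho)&:=\{i\in I_\sigma(v,t):\operatorname{otp}(I_\sigma(v,t)\cap i)\ge\omega\cdot\rho\}.
\end{aligned}$$
We say that $t$ is *heavy at $v$* (for $\sigma$) if $\operatorname{otp}I_\sigma(v,t)\ge\omega^{g+2}$.

**Lemma 3.1.** *The following hold.*

1. *If $I_\sigma(v,t;\rho)\neq\emptyset$ and $\rho'<\rho$, then $I_\sigma(v,t;\rho')$ is infinite.*
2. *If $t$ is heavy at $v$ and $\rho'<\omega^{g+1}$, then $I_\sigma(v,t;\rho')$ is infinite.*
3. *If $\sigma'$ is the initial segment of $\sigma$ of length $\tau'$, then $I_{\sigma'}(v,t;\rho)=I_\sigma(v,t;\rho)\cap\tau'$.*

**Proof.** In the first two cases, $\operatorname{otp}I_\sigma(v,t)\ge\omega\cdot(\rho'+1)=\omega\cdot\rho'+\omega$. The elements of $I_\sigma(v,t)$ in positions $\omega\cdot\rho'+n$, for $n<\omega$, therefore exist and belong to $I_\sigma(v,t;\rho')$. The third statement is immediate from the definitions. ∎

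A *refutation* of $\sigma$ is an obstacle $(H,\lambda,L)$ in which $H$ is a subgraph of $G-W_\sigma$, together with a *level* $i(e)$ for each leg $e$, such that:

- **(R1)** $i(e)\in I_\sigma(r(e),t(e);\rho(e))$ for every leg $e$; and
- **(R2)** any two distinct close legs have different levels.

A state is *good* if it has no refutation. A refutation of the state of length $0$ has no legs, so its graph $H$ satisfies the first outcome of Theorem 2.1.

**Lemma 3.2.** *If $\sigma$ has limit length and all its proper initial segments are good, then $\sigma$ is good.*

**Proof.** A refutation of $\sigma$ uses finitely many levels, so they are all smaller than some $\tau'$ less than the length of $\sigma$. By Lemma 3.1(3), it also refutes the initial segment of length $\tau'$. ∎

### 3.3. Blocked types

A type $(a,b)$ is *blocked at $v$* (for $\sigma$) if some type $(a',b')$ that is heavy at $v$ satisfies $aa'\in E(A)$ and $bb'\notin E(B)$. The last condition includes the case $b=b'$. The next lemma is the only place where we use $A\not\to B$.

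**Lemma 3.3.** *For every state and every $v\in V$, there exists $a\in V(A)$ such that every type of the form $(a,b)$ that is heavy at $v$ is blocked at $v$.*

**Proof.** Suppose not. Then for each $a\in V(A)$ there is $b_a$ such that $(a,b_a)$ is heavy and not blocked at $v$. Let $aa'\in E(A)$. Since $(a',b_{a'})$ is heavy and $(a,b_a)$ is not blocked, $b_ab_{a'}\in E(B)$. Hence $a\mapsto b_a$ is a homomorphism from $A$ to $B$, a contradiction. ∎

## 4. Adding a block

The main step is the following.

**Lemma 4.1.** *Let $\sigma$ be a good state and let $v_0\in V\setminus W_\sigma$. Then $\sigma$ can be extended to a good state by appending one block $X$ containing $v_0$, in such a way that no $x\in X$ receives a type that is heavy at $x$ for $\sigma$.*

We prove this in the next two subsections. Let $\tau$ be the length of $\sigma$ and let $W:=W_\sigma$. The words "heavy" and "blocked" will refer to $\sigma$. For each $v\in V\setminus W$, fix a vertex $\alpha(v)\in V(A)$ given by Lemma 3.3.

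### 4.1. Choosing the block

A *template* $P$ consists of:

- an obstacle $(H,\lambda,L)$ in which $V(H)$ and $L$ are sets of natural numbers;
- a set $L^+\subseteq L$ of legs, no two of which are close; and
- for each $e\in L^+$, an *anchor* $x(e)\in V\setminus W$ with $\alpha(x(e))=a(e)$.

A *copy* of $P$ is an injective homomorphism $h\colon H\to G-W$ with the following two properties.

- **(C1)** For each $e\in L^+$, the vertex $h(r(e))$ is adjacent to $x(e)$ in $G$.
- **(C2)** The legs $e\in L\setminus L^+$ can be given levels $i(e)\in I_\sigma(h(r(e)),t(e);\rho(e))$ so that distinct close legs of $L\setminus L^+$ have different levels.

Distances and weights here are those of the obstacle $(H,\lambda,L)$. In particular, the weights count the legs in $L^+$ as well.

For each template $P$, if some finite subset of $V\setminus W$ meets the image of every copy of $P$, fix one such set $Z_P$. Otherwise let $Z_P:=\emptyset$. Only countably many templates have all their anchors in a given countable set. So, by closing off in $\omega$ steps, we obtain a countable set $X\subseteq V\setminus W$ that contains $v_0$ and includes $Z_P$ for every template $P$ with all its anchors in $X$. This choice has the following consequence.

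> **(∗)** If a template with all its anchors in $X$ has a copy avoiding $X$, then it has a copy avoiding any given finite set.

For $\beta\colon X\to V(B)$, let $\sigma_\beta$ be the state obtained from $\sigma$ by appending $X$ as the block of index $\tau$, with each $x\in X$ given the type $(\alpha(x),\beta(x))$. Call $\beta$ *allowed* if for every $x\in X$ this type is not blocked at $x$. If $\beta$ is allowed then, by the choice of $\alpha$, no $x\in X$ receives a type that is heavy at $x$. So it suffices to find an allowed $\beta$ for which $\sigma_\beta$ is good. Suppose there is none.

Let $\beta$ be allowed, and take a refutation of $\sigma_\beta$. Let $L^+$ be the set of its legs of level $\tau$. By (R2), no two of these are close. By (R1), for each $e\in L^+$ we may choose a neighbour $x(e)\in X$ of $r(e)$ with
$$(\alpha(x(e)),\beta(x(e)))=t(e).$$
After renaming vertices and legs, this gives a template $P_\beta$ with anchors in $X$. By Lemma 3.1(3), the refutation provides a copy of $P_\beta$, and this copy avoids $X$. Hence (∗) applies to $P_\beta$.

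Say that a map $\beta'\colon X\to V(B)$ *fits* a template with anchors in $X$ if $\beta'(x(e))=b(e)$ for all $e\in L^+$. The maps fitting a given template form an open subset of the compact space $V(B)^X$. Each allowed $\beta$ fits $P_\beta$. Each other $\beta$ lies in an open set $\{\beta':\beta'(x)=b\}$, where $(\alpha(x),b)$ is blocked at $x$.

By compactness, there are finitely many templates $P_1,\ldots,P_m$ of the form $P_\beta$, and a finite set $D$ of pairs $(x,b)$ with $x\in X$ and $(\alpha(x),b)$ blocked at $x$, such that:

> **(∗∗)** Every $\beta\colon X\to V(B)$ either fits some $P_s$, or satisfies $\beta(x)=b$ for some $(x,b)\in D$.

Let $Y\subseteq X$ be the finite set consisting of all anchors of $P_1,\ldots,P_m$ and all first coordinates of pairs in $D$. By (∗), we can choose copies of $P_1,\ldots,P_m$ that are pairwise disjoint and avoid $Y$. Identify each template with its copy. Write its obstacle as $(H_s,\lambda_s,L_s)$ and its set of anchored legs as $L_s^+$, and regard the sets $L_s$ as pairwise disjoint. Fix levels $i(e)$ for the legs in $L_s\setminus L_s^+$ as in (C2).

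### 4.2. Gluing

We now construct a refutation of $\sigma$, which will be a contradiction.

Let $H'$ be the graph obtained from $H_1\cup\cdots\cup H_m$ by adding the vertices of $Y$ and the edges $r(e)x(e)$ for all $e\in L_1^+\cup\cdots\cup L_m^+$. By (C1), $H'$ is a subgraph of $G-W$. The set $Y$ is stable in $H'$, and no edge of $H'$ joins two different graphs $H_s$.

Let $\lambda'$ agree with $\lambda_s$ on $H_s$ and with $\alpha$ on $Y$. For $e\in L_s^+$, the vertex $\alpha(x(e))=a(e)$ is adjacent to $\lambda_s(r(e))$. So $\lambda'$ is a homomorphism from $H'$ to $A$.

The set $L'$ of legs of $H'$ consists of two kinds:

- the *old* legs, which are those in $L_s\setminus L_s^+$ for $1\le s\le m$, with their roots and types unchanged; and
- for each $(x,b)\in D$, one *new* leg with root $x$, whose type $(a',b')$ is heavy at $x$ and satisfies $\alpha(x)a'\in E(A)$ and $bb'\notin E(B)$.

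Such a type $(a',b')$ exists because $(\alpha(x),b)$ is blocked at $x$.

**Claim 1.** *$(H',\lambda',L')$ is an obstacle.*

*Proof.* A cycle of $H'$ that avoids $Y$ lies in one $H_s$, and so has length greater than $g$. A cycle that meets $Y$ contains a path in some $H_s$, possibly a single vertex, which it enters and leaves by two distinct edges incident with $Y$. These edges come from two distinct legs in $L_s^+$. Those legs are not close, so the path has length greater than $g$. This proves (O1).

For (O2), place $Y$ first, followed by the graphs $H_s$ in their own orderings. A vertex of $Y$ has no earlier neighbours and is the root of at most $|B|$ legs. At a vertex of $H_s$, each leg that was removed has been replaced by one edge to an earlier vertex. So (O2) holds.

For (O3), suppose that $f\colon H'\to B$ is a homomorphism with $f(r(e))$ adjacent to $b(e)$ for all $e\in L'$. Extend $f|_Y$ arbitrarily to a map $\beta\colon X\to V(B)$. The new legs ensure that $f(x)\ne b$ for every $(x,b)\in D$. By (∗∗), $\beta$ therefore fits some $P_s$. For each $e\in L_s^+$, the vertex $f(r(e))$ is then adjacent to $f(x(e))=b(e)$. The legs in $L_s\setminus L_s^+$ belong to $L'$, so $f(r(e))$ is adjacent to $b(e)$ for them too. This contradicts (O3) for $(H_s,\lambda_s,L_s)$. ∎

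It remains to assign levels. For $e\in L'$, let $n'_d(e)$ and $\rho'(e)$ be computed in $(H',\lambda',L')$. For an old leg $e\in L_s$, let $n_d(e)$ and $\rho(e)$ be computed in $(H_s,\lambda_s,L_s)$. Call such a leg *disturbed* if it is close in $H_s$ to some leg in $L_s^+$, and *undisturbed* otherwise.

**Claim 2.** *Let $e\in L_s$ be an old leg.*

1. *If $e$ is undisturbed, then the legs close to $e$ in the new obstacle are exactly those close to it in $(H_s,\lambda_s,L_s)$, and $\rho'(e)=\rho(e)$.*
2. *If $e$ is disturbed, then $\rho'(e)<\rho(e)$.*

*Proof.* Let $d$ be the least distance in $H_s$ from $e$ to a leg in $L_s^+$, with $d=\infty$ if there is no such leg at finite distance. A path of $H'$ that starts at $r(e)$ and leaves $H_s$ must first reach the root of a leg in $L_s^+$, so it has length at least $d+1$. Consequently, for every integer $j\le d$, the legs of $L'$ at distance $j$ from $e$ in $H'$ are exactly the legs of $L_s\setminus L_s^+$ at distance $j$ from $e$ in $H_s$.

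If $d>g$, this gives the first statement. If $d\le g$, it gives $n'_j(e)=n_j(e)$ for all $j<d$, and $n'_d(e)<n_d(e)$. Hence $\rho'(e)<\rho(e)$. ∎

Let each undisturbed leg keep its level. By (C2) and Claim 2(1), these legs satisfy (R1), and any two of them that are close have different levels.

For every other leg $e\in L'$, the set $I_\sigma(r(e),t(e);\rho'(e))$ is infinite. For a disturbed leg, this follows from (C2), Claim 2(2), and Lemma 3.1(1). For a new leg, it follows from Lemma 3.1(2). Since $L'$ is finite, we can choose levels for these legs from the respective sets so that they differ from each other and from the levels of all undisturbed legs.

Now (R1) and (R2) hold, so we have a refutation of $\sigma$. This contradicts the assumption that $\sigma$ is good, and proves Lemma 4.1. ∎

### 4.3. Putting everything together

**Proof of Theorem 2.1.** Suppose that the first outcome fails. Then the state of length $0$ is good. We construct longer and longer good states by transfinite recursion, using Lemma 4.1 at successor steps and Lemma 3.2 at limit steps. Each step of the first kind adds a vertex, so we eventually reach a state $(X_i)_{i<\tau}$ whose blocks cover $V$.

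Partition $V$ by type, which gives at most $|A||B|$ parts. Well-order $V$ by listing the blocks in order, each with order type at most $\omega$.

Let $v\in X_i$. By Lemma 4.1, the indices $j<i$ for which $X_j$ contains a neighbour of $v$ of the same type as $v$ have some order type $\gamma<\omega^{g+2}$. Also, only finitely many vertices of $X_i$ precede $v$. Hence the earlier neighbours of $v$ in its own part have order type less than
$$\omega\cdot\gamma+\omega<\omega^{g+3}.$$
This is the second outcome. ∎

## 5. Martin's axiom and finite graphs

Theorem 1.2 used only that the ordinal $\omega^{g+3}$ is countable. Theorem 1.4 uses the fact that one countable ordinal bounds the order types at all vertices. Hajnal and Máté [8] showed that Martin's axiom yields a countable colouring of a graph on $\omega_1$ in which the earlier neighbours of each vertex form a finite set or an $\omega$-sequence converging to it. The next lemma extends their result by a standard argument.

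**Lemma 5.1.** *Let $F$ be a well-ordered graph in which the earlier neighbours of every vertex have order type less than $\omega^\omega$. Then the finite partial proper colourings of $F$ with colours in $\omega$, ordered by extension, satisfy the countable chain condition.*

**Proof.** Suppose that $p_\xi$, for $\xi<\omega_1$, are pairwise incompatible. By the $\Delta$-system lemma, we may assume that their domains are $R\cup S_\xi$, where the sets $S_\xi=\{x_\xi^1,\ldots,x_\xi^n\}$ are disjoint from each other and from $R$, and that all $p_\xi$ agree on $R$. Incompatibility then means that any two of the sets $S_\xi$ are joined by an edge.

Passing to a subsequence of length $\omega_1$, we may assume that $(x_\xi^j)_{\xi<\omega_1}$ is increasing for each $j$. Each vertex has only countably many earlier neighbours. So, passing to a further subsequence, we may assume that for $\xi<\eta$ no vertex of $S_\xi$ has an earlier neighbour in $S_\eta$.

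Let $\eta:=\omega^\omega$. For every $\xi<\eta$, there is a pair $(i,j)$ such that $x_\xi^j$ is an earlier neighbour of $x_\eta^i$. In any partition of $\omega^\omega$ into finitely many parts, some part has order type $\omega^\omega$. Hence the earlier neighbours of some $x_\eta^i$ have order type at least $\omega^\omega$, a contradiction. ∎

**Proof of Theorem 1.4.** Let $G$ have fewer than $2^{\aleph_0}$ vertices, and suppose that the second outcome of Theorem 2.1 holds. Apply Lemma 5.1 to the subgraph induced on one part. For each vertex of that part, the partial colourings defined at it form a dense set, so Martin's axiom gives a countable colouring of the part. There are finitely many parts, so $\chi(G)\le\aleph_0$.

Thus the first outcome holds whenever $\chi(G)$ is uncountable. The conclusions of Theorems 1.2 and 1.3 follow as in Section 2. ∎

Theorem 1.2 also gives a way to verify the finite Erdős–Hajnal statement for particular families.

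**Corollary 5.2.** *Let $\mathcal F$ be a class of finite graphs. Suppose that, in the universe or in some forcing extension, there is a graph of chromatic number at least $\aleph_2$ each of whose finite subgraphs is isomorphic to a subgraph of a member of $\mathcal F$. Then for all $g\ge3$ and $k\ge1$, some member of $\mathcal F$ has a $k$-degenerate subgraph with girth greater than $g$ and chromatic number $k+1$.*

**Proof.** Apply Theorem 1.2 in the model in question. The conclusion concerns only finite graphs, so it holds in the ground model as well. ∎

We give two examples.

- Fix two distinct $n$-element sets of integers. Join two $n$-subsets of a linear order when they are interleaved in the same way as this pair. By the Erdős–Rado theorem, on a sufficiently large well-ordered set this graph has chromatic number at least $\aleph_2$. Hence, on a sufficiently long finite order, it contains a subgraph of any prescribed girth and chromatic number at least $k+1$. This covers all generalised shift graphs and Specker graphs, and recovers the result of Tardos and Walczak [18] for shift graphs.

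- Komjáth and Shelah [11, Theorem 2] showed that, for each of their classes $\mathcal K^{n,e}$ and each infinite $\lambda$ with $\lambda^{<\lambda}=\lambda$, a cardinal-preserving forcing adds a $\lambda^+$-chromatic graph whose finite subgraphs are subgraphs of members of $\mathcal K^{n,e}$. First force the continuum hypothesis, and then take $\lambda=\aleph_1$. Corollary 5.2 shows that the members of each class $\mathcal K^{n,e}$ contain subgraphs of arbitrarily large girth and chromatic number.
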